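# The Edge of Minimal Riesz Energy Configurations in an External Field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $N$-point configurations of minimal Riesz $s$-energy in $\mathbb R^d$, $\max\{d-2,0\}<s<d$, in a confining field whose equilibrium measure has a regular edge. The points are known to lie in the support of this measure. We determine the exact order of their distance from its boundary. It is $N^{-2/(d+s+2)}$ for $s<s_*:=\sqrt{d^2+1}-1$ and $N^{-(d-s)/d}$ for $s>s_*$, with an additional factor $\log N$ at $s=s_*$. Behind this empty layer we obtain separation and covering estimates of optimal order, and a local law down to the interparticle distance. For connected supports, the width of the layer is also the exact rate at which the empirical measures converge in the $\infty$-Wasserstein distance.

## 1 Introduction

Let $d\ge1$, $0<s<d$, and $k_s(x):=|x|^{-s}$. The *Riesz potential* of a measure $\sigma$ on $\mathbb R^d$ is $U^\sigma:=k_s*\sigma$. An *external field* is a continuous function $Q:\mathbb R^d\to\mathbb R$ that tends to $+\infty$ at infinity. The associated energy is
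$$I_Q(\sigma):=\int U^\sigma\,d\sigma+2\int Q\,d\sigma .$$
We recall Frostman's theorem (see [13]).

**Proposition 1.** *Among probability measures, $I_Q$ has a unique minimizer $\mu$, the equilibrium measure. Its support $\Sigma$ is compact, and for some constant $F$,*
$$U^\mu+Q\ge F\ \text{ quasi-everywhere},\qquad U^\mu+Q= F\ \text{ quasi-everywhere on }\Sigma. \tag{1}$$

Except in Theorem 4, we assume that $\max\{d-2,0\}<s<d$. We put
$$\alpha:=\frac{d-s}{2}\in(0,1),\qquad \delta(x):=\operatorname{dist}(x,\mathbb R^d\setminus\Sigma),$$
and denote open balls by $B(x,r)$.

**Definition 1.** The measure $\mu$ has a *regular edge* if there are $r_0\in(0,1]$ and $a\ge1$ with the following properties.

(a) For each $p\in\partial\Sigma$ there is a unit vector $e$, the inner normal, with $B(p+r_0e,r_0)\subset\Sigma$ and $B(p-r_0e,r_0)\cap\Sigma=\emptyset$.

(b) $d\mu=\rho\,dx$, where $a^{-1}\delta^{1-\alpha}\le\rho\le a\,\delta^{1-\alpha}$ on $\Sigma$.

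The exponent $1-\alpha$ is the one that occurs at regular points of the fractional obstacle problem [4]. Both conditions hold for the quadratic field (Example 1). They make $U^\mu$ continuous, so (1) holds without exceptional sets.

The discrete problem is to minimize
$$\sum_{i\ne j}k_s(x_i-x_j)+2n\sum_{i=1}^NQ(x_i),\qquad n:=N-1, \tag{2}$$
over $X=\{x_1,\dots,x_N\}\subset\mathbb R^d$. We use only the following property of its minimizers.

**Definition 2.** A set $X$ of $N$ distinct points is *stable* if each $x_i$ minimizes $\sum_{j\ne i}k_s(x-x_j)+nQ(x)$ over $x\in\mathbb R^d$.

Petrache and Serfaty [12] found the term of order $N^{1+s/d}$ in the minimal energy. They also proved that minimizers lie in $\Sigma$ and are $cN^{-1/d}$-separated; see [6, 3] for the sphere. The local equidistribution results of Petrache and Rota Nodari [11] and of Peilen and Serfaty [10] concern the bulk of $\Sigma$. For Coulomb gases at positive temperature, Ameur [1] and Thoma [16] bound how far particles can stray outside $\Sigma$.

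These results leave open where, inside $\Sigma$, a Riesz minimizer ends. A ball centered on $\partial\Sigma$ has $\mu$-measure about $1/N$ when its radius is about
$$\tau:=n^{-1/(d+1-\alpha)}=n^{-2/(d+s+2)},$$
which suggests that the outermost points lie at depth $\tau$. For the logarithmic kernel on the line this is the classical $N^{-2/3}$ law for the largest rescaled Hermite zero [15]. For other exponents on the line, the last particle has been studied numerically and by physical arguments in [7].

We show that this prediction is correct exactly for $s<s_*:=\sqrt{d^2+1}-1$. The true depth is of order
$$\gamma=\gamma_N:=\begin{cases}\tau, & s<s_*,\\ \tau\log n, & s=s_*,\\ n^{-(d-s)/d}, & s>s_*.\end{cases}\tag{3}$$

Section 2 collects the tools from potential theory. In Section 3 we prove that a boundary layer of width $c\gamma$ contains no points. Section 4 gives a local law at all depths beyond $C\gamma$, which shows that this width is sharp. In Section 5 we determine the rate of convergence to $\mu$, treat the boundary layer for $s=d-2$, and state a remaining problem.

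## 2 Potentials on Balls, Domination, and the Field Felt by One Point

From now on $\mu$ has a regular edge, $X$ is stable, and $N\ge N_0$. The number $N_0$ and all constants $c,C>0$ depend only on $d,s,a,r_0$ and $\operatorname{diam}\Sigma$. We write $\asymp$ for two-sided bounds with such constants.

The expected spacing at depth $t\ge0$ and the corresponding size of the potential are
$$\ell(t):=\bigl(n\max\{t,\tau\}^{1-\alpha}\bigr)^{-1/d},\qquad g(t):=\ell(t)^{-s}.$$
Then $\ell\le\tau\le\gamma$ and $n\gamma\ge1$. The function $g$ is nondecreasing, and $g(Kt)\le Kg(t)$ for $K\ge1$. We abbreviate $\delta_i:=\delta(x_i)$ and $\ell_i:=\ell(\delta_i)$.

For $t\ge\tau$ we have
$$g(t)t^{-\alpha}=n^{s/d}\,t^{(s^2+2s-d^2)/(2d)},\qquad g(\tau)\tau^{-\alpha}=n\tau .$$
The exponent of $t$ changes sign at $s=s_*$. Hence, if $t$ runs through any geometric progression of ratio $2$ and $M\ge1$ is fixed, then for large $N$
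$$\sum_{\tau\le t\le r_0}g(t)t^{-\alpha}\le Cn\gamma,\qquad \sum_{M\gamma\le t\le r_0}g(t)t^{-\alpha}\ge c(M)\,n\gamma. \tag{4}$$

We need three classical facts that go back to M. Riesz; see [9, Chapters I and II] and [2]. In the first two, $w=U^\sigma+\text{const}$, where $\sigma$ is a finite signed measure with compact support whose negative part has a bounded density.

*Inversion.* Let
$$Lf(x):=c_{d,s}\,\mathrm{p.v.}\!\int\frac{f(x)-f(z)}{|x-z|^{d+2\alpha}}\,dz,$$
with $c_{d,s}>0$ chosen so that $f=U^{Lf}$ for $f\in C_c^\infty$. Since $\int Lf\,dx=0$, Fubini's theorem gives $\int f\,d\sigma=\int w\,Lf\,dx$. Call $f\in C_c^\infty(B(y,r))$ *adapted to* $B(y,r)$ if $|f|\le1$ and $|D^2f|\le r^{-2}$. For such $f$ we have $|Lf(z)|\le Cr^d(r+|z-y|)^{-d-2\alpha}$, so
$$\Bigl|\int f\,d\sigma\Bigr|\le Cr^d\int\frac{|w(z)|\,dz}{(r+|z-y|)^{d+2\alpha}}. \tag{5}$$

*The Poisson formula.* For $y\in B=B(x_0,r)$,
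$$w(y)=\int_{\mathbb R^d\setminus B}P_B(y,z)\,w(z)\,dz+\int_BG_B(y,x)\,d\sigma(x). \tag{6}$$
Here
$$P_B(y,z)=c\left(\frac{r^2-|y-x_0|^2}{|z-x_0|^2-r^2}\right)^{\alpha}|y-z|^{-d}$$
is a probability density in $z$, and $G_B(y,x)=k_s(y-x)-\int P_B(y,z)k_s(z-x)\,dz$. One has
$$0\le G_B(y,x)\le k_s(y-x),\qquad G_B(y,x_0)\ge k_s(y-x_0)-r^{-s}.$$

*The capacitary measure of a ball.* The measure $\varepsilon_B$ with density $c\,(r^2-|x-x_0|^2)^{-\alpha}$ on $B$ has potential $1$ on $\overline B$. For $z\notin B$,
$$1-U^{\varepsilon_B}(z)=c'\int_0^{|z-x_0|^2/r^2-1}u^{\alpha-1}(1+u)^{-d/2}\,du. \tag{7}$$
In particular, $0\le1-U^{\varepsilon_B}\le C(\operatorname{dist}(\cdot,B)/r)^\alpha$, and $1-U^{\varepsilon_B}\ge c$ outside $B(x_0,2r)$.

**Lemma 1.** *Let $\lambda\neq0$ and $\nu$ be positive measures with compact support and total masses $\|\nu\|\le\|\lambda\|$. Suppose that $\lambda$ has a bounded density. If $U^\lambda\le U^\nu+\kappa$ on $\operatorname{supp}\lambda$ for a real number $\kappa$, then this inequality holds on $\mathbb R^d$.*

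*Proof.* The capacitary measure $\varepsilon$ of $\operatorname{supp}\lambda$ satisfies $U^\varepsilon\le1$ everywhere and $U^\varepsilon=1$ $\lambda$-a.e. Integrating the hypothesis against $\varepsilon$ gives $\|\lambda\|\le\|\nu\|+\kappa\|\varepsilon\|$, so $\kappa\ge0$.

The function $u:=U^\nu+\kappa-U^\lambda$ is lower semicontinuous and tends to $\kappa$ at infinity. A negative infimum would be attained at some $y\notin\operatorname{supp}\lambda$. Formula (6) on a small ball about $y$ would then give $u(y)\ge\int P_B(y,z)u(z)\,dz>u(y)$. ∎

Parts (a) and (b) of the next lemma are the familiar argument that each charge keeps the others out of a ball around it. We follow [6, 12], keeping track of the local density. In the Coulomb case the idea is attributed to Lieb.

**Lemma 2.** *There are numbers $m_i$ and a constant $\eta\in(0,1/10)$ such that the functions*
$$w_i:=\sum_{j\ne i}k_s(\cdot-x_j)-nU^\mu-m_i$$
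*have the following properties.*

(a) *$w_i\ge0$ on $\mathbb R^d$, and $w_i(x_i)=0$.*

(b) *For $j\ne i$, $w_i\ge\ell_j^{-s}$ on $\overline B(x_j,5\eta\ell_j)$. Consequently $|x_i-x_j|>5\eta\max\{\ell_i,\ell_j\}$.*

(c) *$\displaystyle\int w_i(z)\,|z-x_i|^{-d-2\alpha}\,dz\le Cn\delta_i^{1-\alpha}$. In particular, $\delta_i>0$.*

*Proof.* (a) Let $\zeta:=U^\mu+Q-F\ge0$. By stability we can choose $m_i$ so that $w_i+n\zeta\ge0$, with equality at $x_i$. Then $w_i\ge0$ on $\Sigma$, and hence everywhere by Lemma 1 with $\lambda=n\mu$. It follows that $w_i(x_i)=\zeta(x_i)=0$.

(b) On $B=B(x_j,\ell_j)$ we have $\delta\le2\max\{\delta_j,\tau\}$, so $n\rho\le2a\ell_j^{-d}$. For $z\in B$, (6) and (a) give
$$w_i(z)\ge k_s(z-x_j)-\ell_j^{-s}-2a\ell_j^{-d}\int_Bk_s(z-x)\,dx\ge|z-x_j|^{-s}-C\ell_j^{-s}.$$
This proves the first assertion for small $\eta$. The second follows from $w_i(x_i)=0$ and symmetry in $i,j$.

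(c) Apply (6) at the center of a small ball $B=B(x_i,r)$:
$$cr^{2\alpha}\int_{\mathbb R^d\setminus B}\frac{w_i(z)\,dz}{|z-x_i|^{d+2\alpha}}\le n\int_BG_B(x_i,x)\,d\mu(x)\le Cn(\delta_i+r)^{1-\alpha}r^{2\alpha}.$$
Divide by $r^{2\alpha}$ and let $r\to0$. The resulting integral is positive by (b), so $\delta_i>0$. ∎

We write $B_j:=B(x_j,\eta\ell_j)$. These balls have disjoint closures.

## 3 The Point-Free Boundary Layer

We begin with the lower bound on the depth of the points.

**Theorem 1.** *Let $\max\{d-2,0\}<s<d$, and let $\mu$ have a regular edge. For $N\ge N_0$, every stable configuration, and in particular every minimizer of (2), satisfies*
$$\delta(x_i)\ge c\,\gamma_N,\qquad |x_i-x_j|\ge c\,\ell(\delta(x_i))\quad(i\ne j).$$

**Remark 1.** The proof explains the threshold $s_*$. The discreteness of the charges at depth $t$ raises the potential there by about $g(t)$. This pushes the edge inward by about $g(t)t^{-\alpha}/n$. The contributions of the dyadic depths add up. For $s<s_*$ the outermost charges dominate, for $s>s_*$ the bulk does, and for $s=s_*$ all depths contribute equally.

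*Proof.* The separation estimate is Lemma 2(b). Fix $i$. We may assume that $\delta_i\le\gamma$. Place the origin at a point of $\partial\Sigma$ nearest to $x_i$, and let $e$ be the inner normal there. We estimate
$$J:=\int_{\Sigma\cap\{|z|\ge\delta_i\}}\frac{w_i(z)}{|z|^{d+\alpha}}\,dz$$
from both sides.

Let $B:=B(-r_0e,r_0)$ and $D:=B(-\delta_ie,\delta_i/2)\subset B$. For $y\in D$ and $z\in\Sigma$ with $|z|\ge\delta_i$,
$$r_0^2-|y+r_0e|^2\ge r_0\delta_i/2,\qquad |z+r_0e|^2-r_0^2\le C|z|,\qquad |y-z|\le3|z|.$$
Thus $P_B(y,z)\ge c\,\delta_i^\alpha|z|^{-d-\alpha}$. Since $\mu(B)=0$ and $w_i\ge0$, formula (6) gives $w_i\ge c\,\delta_i^\alpha J$ on $D$. The ball $D$ lies within $3\delta_i$ of $x_i$. Restricting the integral in Lemma 2(c) to $D$ therefore yields $c\,\delta_i^{-\alpha}J\le Cn\delta_i^{1-\alpha}$, that is,
$$J\le Cn\delta_i. \tag{8}$$

For the lower bound, let $M\gamma\le t\le r_0$, where $M\ge4$. On $B(te,t/2)$ both $\delta(z)$ and $|z|$ lie between $t/2$ and $3t/2$. Choose $f\ge0$ adapted to this ball with $\int f\,dx\ge ct^d$. Because $|z-x_i|\le C(t+|z-te|)$, estimate (5) and Lemma 2(c) give
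$$\sum_{j\ne i}f(x_j)\ge n\int f\,d\mu-Ct^dn\delta_i^{1-\alpha}\ge\bigl(c-CM^{\alpha-1}\bigr)\,nt^{d+1-\alpha}.$$
Fix $M$ so large that the bracket is positive. Then $B(te,t/2)$ contains at least $c\,(t/\ell(t))^d$ points $x_j$ with $j\ne i$.

For these points $\ell_j\asymp\ell(t)$, and the disjoint balls $B_j$ lie in
$$\Sigma_t:=\Sigma\cap\{t/4\le|z|\le2t\}.$$
By Lemma 2(b), $\int_{\Sigma_t}w_i\,dz\ge c\,t^dg(t)$. As $t$ runs through the numbers $2^{-k}r_0\ge M\gamma$, $k\ge0$, the sets $\Sigma_t$ have bounded overlap and lie in $\{|z|\ge\delta_i\}$. Hence, by (4),
$$J\ge c\sum_tg(t)t^{-\alpha}\ge c\,n\gamma .$$
Together with (8), this gives $\delta_i\ge c\gamma$. ∎

## 4 Distribution of the Points up to the Edge

To show that the empty layer is no wider than $C\gamma$, we need an upper bound for the potential. We first smear the charges in the manner of Onsager (cf. [12, 13]). Let $\lambda_j$ be normalized Lebesgue measure on $B_j$, and put
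$$\lambda:=\sum_{j=1}^N\lambda_j,\qquad m:=\max_jm_j,\qquad v:=U^\lambda-nU^\mu-m .$$
For every $i$,
$$v=w_i-(m-m_i)+U^{\lambda_i}+\sum_{j\ne i}\bigl(U^{\lambda_j}-k_s(\cdot-x_j)\bigr). \tag{9}$$

**Lemma 3.** *We have $v\ge0$ outside $\operatorname{supp}\lambda$. For each $i$, $m-m_i\le C\ell_i^{-s}$, and $|v|\le C\ell_i^{-s}$ on $\overline B_i$.*

*Proof.* The kernel $k_s$ is subharmonic away from $0$, so $U^{\lambda_j}\ge k_s(\cdot-x_j)$ outside $\overline B_j$. The first assertion follows from (9) with an index $i$ for which $m_i=m$.

Now let $i$ be arbitrary and $z\in\overline B_i$. We bound the four terms of (9).

For $2\eta\ell_i\le r\le3\eta\ell_i$, the ball $B(x_i,r)$ contains no other point of $X$. So by (6), $w_i(z)$ is at most its Poisson integral for this ball. Since $\alpha<1$, the average over these $r$ of $P_{B(x_i,r)}(z,u)$, extended by zero for $u\in B(x_i,r)$, is at most $C\ell_i^{2\alpha}|u-x_i|^{-d-2\alpha}$. Lemma 2(c) gives
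$$0\le w_i(z)\le C\ell_i^{2\alpha}\,n\delta_i^{1-\alpha}\le C\ell_i^{-s}. \tag{10}$$

The function $w_j+k_s(\cdot-x_j)+m_j$ does not depend on $j$, so it is at least $m$. Evaluating it on $\partial B_i$ with $j=i$, we get $0\le m-m_i\le C\ell_i^{-s}$. Clearly also $0\le U^{\lambda_i}\le C\ell_i^{-s}$.

Finally, put $r_{ij}:=|x_i-x_j|$. By Lemma 2(b) and Taylor's formula, the $j$-th term of the sum in (9) is at most $C\ell_j^2r_{ij}^{-s-2}$ in absolute value. As $\delta$ is $1$-Lipschitz,
$$(\ell_j/\ell_i)^{\pm1}\le(1+r_{ij}/\tau)^{(1-\alpha)/d}\le C(r_{ij}/\ell_i)^{(1-\alpha)/d}.$$
Since $|2-d|\le d$, it follows that $\ell_j^{2-d}\le C\ell_i^{2-d}(r_{ij}/\ell_i)^{1-\alpha}$. The balls $B_j$ are disjoint, so the sum is at most
$$C\ell_i^{1+\alpha-d}\sum_{j\ne i}\frac{\ell_j^d}{r_{ij}^{\,d+1-\alpha}}\le C\ell_i^{1+\alpha-d}\int_{|x|>\eta\ell_i}\frac{dx}{|x|^{d+1-\alpha}}\le C\ell_i^{-s}.\qquad∎$$

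The next lemma is the main step. We dominate $v$ by a barrier built from the capacitary potentials of nested balls. The barrier draws its charge from $n\mu$, and there is enough charge for it at depths beyond $C\gamma$.

**Lemma 4.** *There is a constant $C_0\ge4$ such that, if $T:=\delta(y)\ge C_0\gamma$, $r>0$, and $f$ is adapted to $B(y,r)$, then*
$$\Bigl|\int f\,d(\lambda-N\mu)\Bigr|\le C\,nT^{1-\alpha}r^d\left[\Bigl(\frac{\ell(T)}r\Bigr)^{2\alpha}+\frac\gamma T\right]. \tag{11}$$

*Proof.* Let $p\in\partial\Sigma$ be nearest to $y$, with inner normal $e$. The ball $B(y,T)$ is tangent to the exterior ball at $p$, so $y=p+Te$.

Let $\mathcal T$ be the set, possibly empty, of numbers $t=2^kT\le r_0$ with $k\ge0$. For $t\in\mathcal T$, the ball $D_t:=B(p+te,\,t-T/2)$ satisfies
$$B(y,T/2)\subset D_t\subset\{\delta\ge T/2\}.$$
Let $\varepsilon_t$ be the convolution of $\varepsilon_{D_t}$ with normalized Lebesgue measure on $B(0,T/4)$. The density of $\varepsilon_{D_t}$ is at most $Ct^{-\alpha}\operatorname{dist}(\cdot,\partial D_t)^{-\alpha}$. Hence $\varepsilon_t$ has density at most $C(tT)^{-\alpha}$, and it is supported in $\{\delta\ge T/4\}$.

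By (7), the function $1-U^{\varepsilon_t}(z)$ is nonnegative, vanishes for $|z-y|\le T/4$, is at most $C(|z-y|/t)^\alpha$, and is at least $c$ for $|z-p|\ge4t$. Define
$$b:=g(T)+\sum_{t\in\mathcal T}g(t)\bigl(1-U^{\varepsilon_t}\bigr).$$
Then (4) gives
$$b(z)\le g(T)+Cn\gamma\,|z-y|^\alpha\,\mathbf 1_{\{|z-y|>T/4\}}. \tag{12}$$

We claim that $b(z)\ge c\,g(\delta(z))$ for all $z$. If $\delta(z)\le4T$ or $T>r_0$, the term $g(T)$ suffices. Otherwise take the largest $t\in\mathcal T$ with $4t\le\delta(z)$. Then $|z-p|\ge4t$ and $t\ge\min\{\delta(z)/8,\,r_0/2\}\ge c\,\delta(z)$, so the term with index $t$ suffices.

On $\overline B_j$ we have $g(\delta(z))\asymp\ell_j^{-s}$. By Lemma 3 there is thus a constant $A$, independent of $C_0$, such that $|v|\le Ab$ on $\operatorname{supp}\lambda$. Consider
$$\nu:=n\mu-A\sum_{t\in\mathcal T}g(t)\,\varepsilon_t .$$
The subtracted measure lives on $\{\delta\ge T/4\}$. By (4), its density is at most
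$$CA\,n\gamma\,T^{-\alpha}\le(CA/C_0)\,nT^{1-\alpha}.$$
On the same set $n\rho\ge nT^{1-\alpha}/(4a)$. So $\nu\ge0$ if $C_0$ is large, and $\|\nu\|\le n<\|\lambda\|$.

The inequality $v\le Ab$ has the form $U^\lambda\le U^\nu+\kappa$. By Lemma 1 it holds everywhere. Since $v\ge0$ outside $\operatorname{supp}\lambda$, we conclude that $|v|\le Ab$ on $\mathbb R^d$. Now (5) and (12) give
$$\Bigl|\int f\,d(\lambda-n\mu)\Bigr|\le Cr^d\bigl(g(T)r^{-2\alpha}+n\gamma T^{-\alpha}\bigr).$$
Replacing $n\mu$ by $N\mu$ costs at most $Cr^d\le Cr^dn\gamma T^{-\alpha}$. As $g(T)=nT^{1-\alpha}\ell(T)^{2\alpha}$, this is (11). ∎

Our second main result follows.

**Theorem 2.** *Under the assumptions of Theorem 1, there are constants $C_1,C_2$ with the following property. Let $T:=\delta(y)\ge C_1\gamma_N$ and $\ell(T)\le r\le T/2$. For every $f$ adapted to $B(y,r)$,*
$$\Bigl|\sum_{i=1}^Nf(x_i)-N\int f\,d\mu\Bigr|\le C\Bigl(\frac r{\ell(T)}\Bigr)^d\left[\Bigl(\frac{\ell(T)}r\Bigr)^{d-s}+\frac{\gamma_N}T\right]. \tag{13}$$
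*Moreover, the ball $B(y,C_2\ell(T))$ contains at least two points of $X$.*

*Proof.* Let $T\ge C_0\gamma$. If $B_j$ meets $B(y,r)$, then $\ell_j\asymp\ell(T)$. There are at most $C(r/\ell(T))^d$ such indices. For each of them, Taylor's formula gives
$$\Bigl|f(x_j)-\int f\,d\lambda_j\Bigr|\le C(\ell(T)/r)^2\le C(\ell(T)/r)^{2\alpha}.$$
Since $nT^{1-\alpha}=\ell(T)^{-d}$, estimate (13) follows from (11).

For the last assertion, take $r=C_2\ell(T)$ and an adapted $f\ge0$ with $\int f\,dx\ge cr^d$. If $C_1\ge\max\{C_0,2C_2\}$, then $r\le T/2$, and (13) gives
$$\sum_if(x_i)\ge C_2^{\,d}\bigl(c-CC_2^{-2\alpha}-C/C_1\bigr).$$
This exceeds $1$ when first $C_2$ and then $C_1$ are chosen large. ∎

**Corollary 1.** *Under the assumptions of Theorem 1,*
$$c\,\gamma_N\le\operatorname{dist}(p,X)\le C\gamma_N\qquad\text{for every }p\in\partial\Sigma .$$
*If $s<s_*$, then moreover $\min_{j\ne i}|x_i-x_j|\asymp(N\rho(x_i))^{-1/d}$ for every $i$.*

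*Proof.* The lower bound on $\operatorname{dist}(p,X)$ is Theorem 1. For the upper bound, apply Theorem 2 at $y=p+C_1\gamma e$.

Let $s<s_*$, so that $\gamma=\tau$. Theorem 1 gives $\ell_i\asymp(N\rho(x_i))^{-1/d}$ and the lower bound on $|x_i-x_j|$. If $\delta_i\ge C_1\tau$, the upper bound follows from Theorem 2 at $y=x_i$. Otherwise $\ell_i\asymp\tau$, and we apply it at the point of depth $C_1\tau$ on the normal through $x_i$. ∎

## 5 Transport Distance, the Newtonian Kernel, and Quadratic Fields

For probability measures $\sigma_1,\sigma_2$, let $W_\infty(\sigma_1,\sigma_2)$ be the infimum of all $R$ such that some coupling of $\sigma_1$ and $\sigma_2$ is supported in $\{|x-y|\le R\}$. Let $\mu_N$ be the measure with mass $1/N$ at each point of $X$.

**Theorem 3.** *Under the assumptions of Theorem 1, suppose that $\Sigma$ is connected. Then*
$$c\,\gamma_N\le W_\infty(\mu_N,\mu)\le C\gamma_N .$$

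**Remark 2.** We pass from discrepancy to transport through a marriage theorem, as do Laczkovich [8] and Sodin and Tsirelson [14] for Lebesgue measure. Here the multiscale decomposition must also respect the vanishing of $\rho$ at $\partial\Sigma$.

*Proof.* The lower bound follows from Theorem 1, because $\mu$ has mass at arbitrarily small depths. For the upper bound, put $\sigma:=\lambda/N-\mu$ and $r_1:=r_0/300$.

We start with a geometric observation. If $r\le r_1$, $\delta(y)\ge r$, $\delta(y')\ge r$ and $|y-y'|\le12r$, then
$$\delta\ge3r/4\quad\text{on the segment }[y,y']. \tag{14}$$
Otherwise some point of the segment has the form $z=z_0+\frac34re$, with $z_0\in\partial\Sigma$ and $e$ the inner normal at $z_0$. One endpoint, say $y$, satisfies $(y-z)\cdot e\le0$. Then $|y-(z_0-r_0e)|^2\le(r_0+\frac34r)^2+144r^2$. The exterior ball at $z_0$ now gives $\delta(y)\le\frac34r+72r^2/r_0<r$, a contradiction.

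Let $h:=M\gamma$, where $M\ge C_0$ will be chosen at the end. The constants below do not depend on $M$. The letter $r$ runs through the numbers $2^kh\le r_1$, $k\ge0$.

Let $Y_r$ be a maximal $r$-separated subset of $\{\delta\ge r\}$. Each point of $\Sigma$ is within $2r$ of $Y_r$. We can therefore choose nonnegative $\psi^r_y\in C_c^\infty(B(y,4r))$, $y\in Y_r$, whose sum is $1$ on the $r$-neighborhood of $\Sigma$, with $\psi_y^r\ge c$ on $B(y,r)$ and $|D^j\psi^r_y|\le Cr^{-j}$ for $j\le2$. This neighborhood contains $\operatorname{supp}\sigma$.

If $y\in Y_r$ and $f$ is a bounded multiple of a function adapted to $B(y,4r)$, then (11) gives
$$\Bigl|\int f\,d\sigma\Bigr|\le Cr^d\delta(y)^{1-\alpha}E(r,\delta(y)),\qquad E(r,T):=\Bigl(\frac{\ell(r)}r\Bigr)^{2\alpha}+\frac\gamma T. \tag{15}$$
Since $r(\ell(r)/r)^{2\alpha}=g(r)r^{-\alpha}/n$, estimate (4) yields
$$\sum_{r\le4T}r\,E(r,T)\le C\gamma\qquad\text{for every }T>0. \tag{16}$$

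Define probability measures $p,q$ on $Y_h$ by
$$p_y:=\frac1N\int\psi^h_y\,d\lambda,\qquad q_y:=\int\psi^h_y\,d\mu\asymp h^d\delta(y)^{1-\alpha}.$$
Then $W_\infty(\mu_N,p)\le5h$ and $W_\infty(\mu,q)\le4h$. For $S\subset Y_h$, let $S^+$ consist of the points of $Y_h$ within $8h$ of $S$. By the weighted marriage theorem (max-flow min-cut), $W_\infty(p,q)\le8h$ provided that $p(S)\le q(S^+)$ for all $S$. With $\varphi:=\sum_{y\in S}\psi^h_y$, this condition reads
$$\int\varphi\,d\sigma\le q(S^+\setminus S). \tag{17}$$

Let $Z$ be the set of $y\in Y_h$ that lie within $8h$ of both $S$ and $Y_h\setminus S$. Each such point is within $8h$ of a point of $S^+\setminus S$, whose weight is comparable. Hence $q(Z)\le Cq(S^+\setminus S)$. At points of $\Sigma$ farther than $2h$ from $Z$, the function $\varphi$ is locally constant. Therefore
$$\int|\nabla\varphi|\,d\mu\le Ch^{-1}q(Z). \tag{18}$$

Let $\bar\varphi^{\,r}_y$ be the mean of $\varphi$ over $B(y,r/4)$, and set $\varphi_r:=\sum_{y\in Y_r}\bar\varphi^{\,r}_y\psi^r_y$. We estimate $\int\varphi\,d\sigma$ by telescoping over $r$.

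At the smallest scale, $\bar\varphi^{\,h}_y=\mathbf 1_S(y)$ unless $y\in Z$. By (15) and (16),
$$\Bigl|\int(\varphi-\varphi_h)\,d\sigma\Bigr|\le C\frac\gamma h\,q(Z).$$

For two consecutive scales we have, on $\operatorname{supp}\sigma$,
$$\varphi_r-\varphi_{2r}=\sum_{y\in Y_r,\ y'\in Y_{2r}}\bigl(\bar\varphi^{\,r}_y-\bar\varphi^{\,2r}_{y'}\bigr)\,\psi^r_y\,\psi^{2r}_{y'} .$$
Only pairs with $|y-y'|\le12r$ contribute. Let $V$ be the convex hull of $B(y,r/4)\cup B(y',r/2)$. By (14), $\delta\ge r/4$ on $V$, and hence $\delta\asymp\delta(y)$ there. Poincaré's inequality gives
$$\bigl|\bar\varphi^{\,r}_y-\bar\varphi^{\,2r}_{y'}\bigr|\le Cr^{1-d}\int_V|\nabla\varphi|\,dx. \tag{19}$$
For fixed $r$ the sets $V$ have bounded overlap. So (15) yields
$$\Bigl|\int(\varphi_r-\varphi_{2r})\,d\sigma\Bigr|\le C\int_{\{\delta\ge r/4\}}r\,E(r,\delta(x))\,|\nabla\varphi(x)|\,d\mu(x).$$
By (16), the sum of these terms over $r$ is at most $C\gamma\int|\nabla\varphi|\,d\mu$.

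At the largest scale $r>r_1/2$, so $Y_r$ has bounded cardinality. The graph joining its points at distance at most $8r$ is connected, because $\Sigma$ is. Arguing as for (19), we see that any two of the means $\bar\varphi^{\,r}_y$ differ by at most $C\int|\nabla\varphi|\,d\mu$. Since $\sigma$ has total mass zero, (15) and (16) give $|\int\varphi_r\,d\sigma|\le C\gamma\int|\nabla\varphi|\,d\mu$.

Adding these estimates and using (18), we obtain
$$\Bigl|\int\varphi\,d\sigma\Bigr|\le\frac CM\,q(S^+\setminus S).$$
Thus (17) holds for a sufficiently large constant $M$, and $W_\infty(\mu_N,\mu)\le17M\gamma$. ∎

The proof of Theorem 1 uses the nonlocality of $L$. For the Newtonian kernel, unique continuation takes its place.

**Theorem 4.** *Let $d\ge3$ and $s=d-2$. Suppose that Definition 1 holds with $\alpha=1$, that $\rho$ is continuous on $\Sigma$, and that $U^\mu+Q>F$ outside $\Sigma$. Then there is $c=c(Q,d)>0$ such that, for large $N$, every stable configuration satisfies $\delta(x_i)\ge cN^{-1/d}$ for all $i$.*

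*Proof.* Now $\ell\equiv\tau=n^{-1/d}$. Lemma 1 and Lemma 2(a),(b) hold by the classical minimum principle and Poisson formula. Since $\zeta(x_i)=0$, we have $X\subset\Sigma$. Estimate (10) follows from Harnack's inequality, because $w_i\ge0$, $w_i(x_i)=0$, and $|\Delta w_i|\le Cn$ on $B(x_i,5\eta\tau)$. The rest of the proof of Lemma 3 is simpler than before, since $U^{\lambda_j}=k_s(\cdot-x_j)$ outside $B_j$ by Newton's theorem. Lemma 1 then gives $|v|\le C\tau^{-s}$ everywhere. By (9), $w_i\le C\tau^{-s}$ outside $\bigcup_{j\ne i}B_j$.

Suppose that $\delta_i/\tau\to0$ along a sequence of stable configurations and indices $i$ with $N\to\infty$. After passing to a subsequence, the uniformly separated sets $\{(x_j-x_i)/\tau:j\ne i\}$ converge locally to a discrete set $\Xi\not\ni0$ in a half-space $H=\{z\cdot e\ge0\}$. By elliptic estimates, we may also assume that $\tau^sw_i(x_i+\tau z)$ converges in $C^1_{\rm loc}(\mathbb R^d\setminus\Xi)$ to a function $u$. This limit satisfies
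$$u\ge0,\qquad u(0)=0,\qquad \Delta u=\kappa\,\mathbf 1_H\ \text{ in }\mathbb R^d\setminus\Xi$$
for some $\kappa>0$, and it is bounded outside the $\eta$-neighborhood of $\Xi$.

As $\nabla u(0)=0$, Hopf's lemma forces $u=0$ outside $H$. The function $u-\frac\kappa2(z\cdot e)_+^2$ is harmonic on the connected set $\mathbb R^d\setminus\Xi$ and vanishes on a half-space, so it vanishes identically. This contradicts the bound on $u$. ∎

**Example 1.** Let $Q(x)=|x|^2$ and $\max\{d-2,0\}<s<d$. Then $\Sigma=\overline B(0,R)$ for some $R=R(d,s)$, and $\rho$ is a multiple of $(R^2-|x|^2)^{1-\alpha}$; see [5]. Theorems 1–3 apply, and the minimizers of (2) satisfy
$$R-\max_i|x_i|\asymp W_\infty(\mu_N,\mu)\asymp\gamma_N .$$
Replacing $n$ by $N$ in (2) dilates the minimizers by a factor $1+O(1/N)$, which does not affect these orders.

For electrons in a planar parabolic trap ($d=2$, $s=1<\sqrt5-1$), the order is $N^{-2/5}$. On the line it is $N^{-2/(s+3)}$ for $0<s<\sqrt2-1$, and $N^{s-1}$ for $\sqrt2-1<s<1$.

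**Problem 1.** Our results give orders of magnitude but no asymptotic constants. For minimizers of (2) and $p\in\partial\Sigma$, does $\operatorname{dist}(p,X)/\gamma_N$ converge when $s\ge s_*$? If so, can the limit be expressed through $\mu$ and the next-order energy constant of [12]?
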